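\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Zset{{\mathbb Z}}
\def\Qset{{\mathbb Q}}
\def\Cset{{\mathbb C}}
\def\Dscr{{\cal D}}
\def\Escr{{\cal E}}
\def\tilde{\widetilde}
\def\hat{\widehat}

\begin{document}

\begin{center}
{\large\bf Exchange relations over valued fields and\\
Robbins' conjecture on Dodgson condensation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract.} \small
Quadratic relations allow one to compute the minors of a matrix one after
another, at the price of a division in each step. Robbins conjectured that when
Dodgson's condensation is run in $p$-adic floating-point arithmetic, the number
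of lost digits is at most the largest valuation of a divisor, however many
divisions are made. We prove this conjecture. We obtain the same sharp bound
for every sequence of mutations in every skew-symmetrizable cluster algebra of
geometric type, and for arbitrary nonzero initial data, with valuations
measured from the solution of the tropical recurrence. Applications are given
to Somos sequences, Pl\"ucker relations and functions generated by planar flows.
\end{quote}

\parskip=3pt

\section{Introduction} \label{sec:intr}

This paper deals with three-term relations used as recurrences. Our aim is to
find out how far the computed values can drift from the true ones when each
relation is satisfied only up to a rounding error.

Danilov, Karzanov and Koshevoy~\cite{DKK} characterized the quadratic relations
that hold for all functions generated by planar flows over commutative
semirings. The minors of matrices and their tropical analogues are the main
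examples. They also showed~\cite[Sec.~7]{DKK} that, when division is available,
three-term relations recover such a function from its values on a basis, and
that every value is a Laurent polynomial in the basic ones. Thus the divisions
made along the way cancel. This cancellation depends on the relations being
exact. We will see that over a non-archimedean field a precise form of it
survives rounding.

Throughout, $K$ is a field with a discrete valuation
$\nu:K\to\Zset\cup\{\infty\}$, its valuation ring is $R$, and $\pi$ is an
element with $\nu(\pi)=1$. The standard examples are $\Qset_p$ and fields of
formal Laurent series. For an integer $N\ge1$, the set
 $$
 E_N:=1+\pi^NR
 $$
is a multiplicative group. Its elements are the relative errors of arithmetic
with $N$ significant digits. We write $[n]$ for $\{1,\ldots,n\}$, and $[b]_+$
for $\max\{b,0\}$.

The oldest recurrence of this kind is Dodgson's condensation~\cite{Do}. Given
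an $n\times n$ matrix, let $D_k(i,j)$ be its minor in the rows $i,\ldots,i+k-1$
and the columns $j,\ldots,j+k-1$, and put $D_0:=1$. Then
 \begin{multline} \label{eq:dodg}
 D_{k+1}(i,j)\,D_{k-1}(i+1,j+1)\\
 =D_k(i,j)\,D_k(i+1,j+1)-D_k(i+1,j)\,D_k(i,j+1).
 \end{multline}

\noindent\textbf{Definition 1.} An \emph{$N$-condensation} of the matrix is an
array $\tilde D$ such that $\tilde D_0=1$, $\tilde D_1=D_1$, and for
$k\in[n-1]$ and $i,j\in[n-k]$,
 \begin{equation} \label{eq:ncond}
 \tilde D_{k+1}(i,j)=
 \frac{\alpha\,\tilde D_k(i,j)\,\tilde D_k(i+1,j+1)
      -\beta\,\tilde D_k(i+1,j)\,\tilde D_k(i,j+1)}
      {\tilde D_{k-1}(i+1,j+1)},
 \end{equation}
where $\alpha,\beta\in E_N$ depend on $k,i,j$ in an arbitrary way. The
denominators in~\eqref{eq:ncond} are assumed to be nonzero and are called the
\emph{divisors}.
\medskip

\noindent\textbf{Remark 1.} This covers floating-point computation with $N$
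digits. Rounding an initial value, a product or a quotient multiplies it by an
element of $E_N$. Filling in unknown digits after a cancellation amounts to
multiplying an operand by such an element. All these factors can be absorbed
into $\alpha$ and $\beta$.
\medskip

For a matrix over $R$, a division by $d$ can cost $\nu(d)$ digits, so one
expects the losses of successive levels to add up. On the basis of experiments,
Robbins~\cite{Ro} conjectured that the total loss is at most the \emph{maximum}
of the valuations of the divisors. We prove this (Theorem~\ref{tm:robbins}):
\smallskip

\emph{if all divisors of an $N$-condensation of a matrix over $R$ have
valuation at most $r\le N$, then all computed minors are correct modulo
$\pi^{N-r}$.}
\smallskip

In fact, the property belongs to exchange relations in general. Let us recall
them from~\cite{FZ}. An \emph{exchange matrix} is an integer $m\times\ell$
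matrix $B=(b_{ij})$, $m\ge\ell\ge1$, whose top $\ell\times\ell$ block becomes
skew-symmetric after multiplying its rows by positive numbers. The indices in
$[\ell]$ are called \emph{mutable}, and the others \emph{frozen}. A mutable
index $k$ determines two coprime monomials
 $$
 M_k^+(x):=\prod\nolimits_{i}x_i^{[b_{ik}]_+},\qquad
 M_k^-(x):=\prod\nolimits_{i}x_i^{[-b_{ik}]_+},
 $$
neither of which contains $x_k$. It also determines a new exchange matrix
$\mu_kB=(b'_{ij})$, the \emph{mutation} of $B$ at $k$:
 \begin{equation} \label{eq:mut}
 b'_{ij}:=\begin{cases}
 -b_{ij} & \text{if $k\in\{i,j\}$,}\\
 b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+ & \text{otherwise.}
 \end{cases}
 \end{equation}

Fix $B$ and a sequence $k_1,\ldots,k_T$ of mutable indices. Put $B^0:=B$ and
$B^t:=\mu_{k_t}B^{t-1}$. (A superscript $t$ always indicates the step.)
\medskip

\noindent\textbf{Definition 2.} An \emph{$N$-run} from a vector $a\in K^m$ is a
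sequence of vectors $\tilde a^0=a,\tilde a^1,\ldots,\tilde a^T$ with the
following property. Step $t$ changes only the coordinate $k=k_t$, its
\emph{divisor} $d_t:=\tilde a^{t-1}_k$ is nonzero, and
 \begin{equation} \label{eq:run}
 d_t\,\tilde a^t_k=\alpha_t\,M_k^+(\tilde a^{t-1})+\beta_t\,M_k^-(\tilde a^{t-1})
 \qquad\text{for some $\alpha_t,\beta_t\in E_N$},
 \end{equation}
where the monomials are those of $B^{t-1}$.
\medskip

Starting from indeterminates $x_1,\ldots,x_m$ and taking $\alpha_t=\beta_t=1$,
the same rule produces the \emph{cluster variables} $X^t_i$. They are Laurent
polynomials~\cite{FZ}. So for $a\in(K^\times)^m$ the \emph{exact values}
$a^t_i:=X^t_i(a)$ are well defined, even if some of them vanish.

The recurrence also makes sense over the semiring $(\Zset,\min,+)$. Define the
\emph{tropical solution} $g^0,\ldots,g^T\in\Zset^m$ by $g^0_i:=\nu(a_i)$ and,
at step $t$, by changing the coordinate $k=k_t$ according to
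 \begin{equation} \label{eq:trop}
 g^t_k+g^{t-1}_k=\min\Bigl\{\sum\nolimits_i[b^{t-1}_{ik}]_+\,g^{t-1}_i,\;
                            \sum\nolimits_i[-b^{t-1}_{ik}]_+\,g^{t-1}_i\Bigr\}.
 \end{equation}
These would be the valuations of the exact values if no cancellation occurred.
We call $\nu(d_t)-g^{t-1}_{k_t}$ the \emph{excess} of the divisor $d_t$. When
the initial values are units, $g=0$ and the excess is just the valuation. Our
main result (Theorem~\ref{tm:main}) says that
\smallskip

\emph{if all divisors of an $N$-run have excess at most $r\le N$, then
$\nu(\tilde a^t_i-a^t_i)\ge g^t_i+N-r$ for all $t$ and $i$.}
\smallskip

\noindent The loss $r$ involves no factor depending on the exchange matrix or on
the length of the run, and it cannot be reduced.

Robbins' conjecture was put in the above form by Kedlaya and Propp~\cite{KP}.
They asked whether it extends to other recurrences with the Laurent property,
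and proved its analogue for number friezes. The closest earlier work known to us
is due to Buhler and Kedlaya and was announced in lectures~\cite{BK}. Treating
the errors as indeterminates in a deformed Laurent phenomenon, they bounded the
loss by $3r$ for condensation, and by a multiple of $r$ depending on the
recurrence in other cases. The Somos-4 recurrence is also studied, by a
differential method, in~\cite{CRV}. We do not use these results.

Our method is to regard an error as a change of coefficients. We give the $k$th
exchange relation two independent coefficients $u_k,v_k$, and consider a ring
$U$ which contains all future values. This ring is a variant of the upper bound
of Berenstein, Fomin and Zelevinsky~\cite{BFZ}. The key observation is that $U$
is preserved by the substitution $u_k\mapsto u_k+sx_k$. Consequently, an error
$\varepsilon$ made in a step with divisor $d$ changes the value of every element
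of $U$ by a multiple of $\varepsilon/d$. After that we are again on an exact
solution, with slightly different coefficients and with all of $U$ still
integral. So the next error is handled in the same way, and is merely added to
the previous one.

Section~\ref{sec:seeds} introduces the ring $U$ and proves the lemmas behind the
method. Section~\ref{sec:main} states and proves the main theorem.
Section~\ref{sec:examples} gives examples, including one showing sharpness.
Robbins' conjecture is derived in Section~\ref{sec:robbins}. In
Section~\ref{sec:flows} we return to Pl\"ucker relations and planar flows.
Recurrences with three or more terms on the right, such as Somos-6, are outside
the scope of our theorem.

\section{Seeds and their rings} \label{sec:seeds}

Let $F$ be a field of rational functions in $m+2\ell$ variables over $\Qset$.
By a \emph{seed} we mean a quadruple $\Sigma=(B,x,u,v)$, where $B$ is an
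exchange matrix and the elements
$x_1,\ldots,x_m,u_1,\ldots,u_\ell,v_1,\ldots,v_\ell$ freely generate $F$. For
$j\in[\ell]$, put
 $$
 P_j:=u_jM_j^++v_jM_j^-,\qquad y_j:=P_j/x_j,
 $$
where $M_j^\pm$ stands for $M_j^\pm(x)$. Let $c$ be the product of all $u_j$ and
$v_j$. We define subrings of $F$ by
 \begin{gather*}
 L_j^+:=\Zset\bigl[u,\,v,\,x,\;y_j,\;x_i^{-1}\ (i\in[\ell]-\{j\})\bigr],
 \qquad L_j:=L_j^+[1/c],\\
 U^+:=\bigcap\nolimits_{j\in[\ell]}L_j^+,\qquad
 U=U(\Sigma):=\bigcap\nolimits_{j\in[\ell]}L_j=U^+[1/c].
 \end{gather*}
Note that $x_j$ is not inverted in $L_j$, and that the frozen variables are
never inverted. All $x_i$ and all $y_j$ belong to $U^+$. Each $L_j^+$ is
contained in
 $$
 L^+:=\Zset[u,v,x,x_1^{-1},\ldots,x_\ell^{-1}].
 $$

A ring homomorphism $\theta:U(\Sigma)\to R$ is called a \emph{point} of
$\Sigma$. A point sends $u_j$ and $v_j$ to units, but it need not send $x_j$ to
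a unit.

\begin{lemma} \label{lm:prime}
The element $x_j$ is prime in $L_j$. It does not divide any polynomial
$Q\in\Zset[u,v,x]$ which is free of $u_j$ and satisfies $Q|_{x_j=0}\ne0$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the ring generated by all $u_i^{\pm1},v_i^{\pm1}$, the $x_i$
with $i\ne j$, and the $x_i^{-1}$ with $i\in[\ell]-\{j\}$. It is factorial and
contains $P_j$. As a polynomial, $P_j$ has degree one in $u_j$, with coprime
coefficients, so it is irreducible. Since it is not a monomial, it is prime in
$\Lambda$.

The ring $\Lambda[X,Y]/(XY-P_j)$ is spanned over $\Lambda$ by $1$ and the powers
$X^e,Y^e$, $e\ge1$. Their images $1,\,x_j^e,\,P_j^ex_j^{-e}$ in
$L_j=\Lambda[x_j,y_j]$ are linearly independent over $\Lambda$. Hence this ring
is isomorphic to $L_j$, and
 $$
 L_j/(x_j)\cong\bigl(\Lambda/(P_j)\bigr)[Y]
 $$
is a domain. The class of $Q$ in it is that of $Q|_{x_j=0}$. This class is
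nonzero, because every nonzero multiple of $P_j$ in $\Lambda$ contains at least
two different powers of $u_j$.
\end{proof}

The \emph{mutation} of $\Sigma$ at $k$ is $\mu_k\Sigma:=(\mu_kB,x',u',v')$,
where
 \begin{equation} \label{eq:seedmut}
 \begin{gathered}
 x'_k:=y_k,\qquad u'_k:=v_k,\qquad v'_k:=u_k,\\
 x'_i:=x_i,\qquad u'_j:=u_j\,u_k^{[b_{kj}]_+},\qquad
 v'_j:=v_j\,v_k^{[-b_{kj}]_+}\qquad(i,j\ne k).
 \end{gathered}
 \end{equation}
This is again a seed, and $u',v'$ generate the same multiplicative group as
$u,v$. The next lemma is a version of the invariance of upper
bounds~\cite[Theorem~1.5]{BFZ}. We include a proof, since our coefficients are
not normalized and our frozen variables are not invertible.

\begin{lemma} \label{lm:mut}
$U(\mu_k\Sigma)\subseteq U(\Sigma)$.
\end{lemma}
\begin{proof}
Mark the objects attached to $\mu_k\Sigma$ with primes, and let $f\in U'$. We
have $P'_k=P_k$ and $y'_k=x_k$. Therefore $L'_k=L_k$, and $f\in L_k$. It remains
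to show that $f\in L_j$ for a given $j\ne k$.

Let $z$ be the product of the frozen variables, and put $S:=L_j[1/(zP_k)]$. In
$S$, the element $y_k$ and all $x_i$ with $i\ne j$ are invertible. We assert that
 \begin{equation} \label{eq:inS}
 L'_j\subseteq S.
 \end{equation}
The only generator of $L'_j$ that needs checking is $y'_j=P'_j/x_j$. Put
$b:=b_{kj}$. If $b=0$, then $P'_j=P_j$ and $y'_j=y_j$. The case $b<0$ turns into
the case $b>0$ when we negate $B$ and swap $u$ with $v$. So let $b>0$.

Then $b_{jk}<0$, whence $x_j$ divides $M_k^-$. Therefore,
 $$
 q:=\frac{u_kM_k^+}{P_k}=1-\frac{v_kM_k^-}{P_k}\;\in\;1+x_jS.
 $$
By~\eqref{eq:mut}, $b'_{kj}=-b$, and $b'_{ij}=b_{ij}+b\,[b_{ik}]_+$ for
$i\ne k$. Together with $x_ky_k=P_k$ and~\eqref{eq:seedmut}, this gives
 $$
 \frac{u'_jM'^{+}_j}{v'_jM'^{-}_j}=\frac{u_jM_j^+}{v_jM_j^-}\;q^b .
 $$
Since $v'_j=v_j$, it follows that
 $$
 P'_j=\frac{M'^{-}_j}{M_j^-}\,\bigl(P_j+u_jM_j^+(q^b-1)\bigr).
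 $$
The first factor is a Laurent monomial in $y_k$ and the $x_i$ with $i\ne j$, so
it lies in $S$. The second factor lies in $x_jS$, because $P_j=x_jy_j$. This
proves~\eqref{eq:inS}.

Thus $f=h/(zP_k)^e$ for some $h\in L_j$ and $e\ge0$. On the other hand,
$f\in L_k\subseteq L_j[1/x_j]$. Write $f=h_1/x_j^{e_1}$ with $h_1\in L_j$ and
$e_1\ge0$ minimal. If $e_1>0$, then $x_j$ divides $h_1(zP_k)^e$ in $L_j$. The
polynomial $zP_k$ is free of $u_j$. It does not vanish at $x_j=0$, since $x_j$
divides at most one of $M_k^+,M_k^-$. By Lemma~\ref{lm:prime}, $x_j$ divides
$h_1$, contrary to the choice of $e_1$. So $e_1=0$ and $f\in L_j$.
\end{proof}

The following lemma is the heart of the method. It lets us reset the two
coefficients of one relation while keeping all variables of the seed. The price
depends only on the variable by which this relation divides.

\begin{lemma} \label{lm:shift}
Let $\theta$ be a point of $\Sigma$, let $k\in[\ell]$, and let $J$ be an ideal of
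$R$. Let $\alpha,\beta$ be units of $R$ such that
 $$
 \alpha-\theta(u_k)\in\theta(x_k)J\qquad\text{and}\qquad
 \beta-\theta(v_k)\in\theta(x_k)J.
 $$
Then $\Sigma$ has a point $\hat\theta$ such that:
\begin{itemize}
\item[\rm(i)] $\hat\theta(u_k)=\alpha$ and $\hat\theta(v_k)=\beta$;
\item[\rm(ii)] $\hat\theta$ agrees with $\theta$ on all $x_i$, and on $u_j,v_j$
for $j\ne k$;
\item[\rm(iii)] $\hat\theta(f)\equiv\theta(f)\pmod J$ for every $f\in U$.
\end{itemize}
\end{lemma}
\begin{proof}
Take new indeterminates $s_1,s_2$. Let $\sigma:L^+\to L^+[s_1,s_2]$ be the
homomorphism given by
 $$
 u_k\mapsto u_k+s_1x_k,\qquad v_k\mapsto v_k+s_2x_k,
 $$
and fixing the other generators. For $j\ne k$, the polynomial $P_j$ is free of
$u_k,v_k$, so $\sigma(y_j)=y_j$. Also
 $$
 \sigma(y_k)=y_k+s_1M_k^++s_2M_k^-.
 $$
Hence $\sigma$ maps every generator of $L_j^+$ into $L_j^+[s_1,s_2]$, for each
$j\in[\ell]$, including $j=k$. Therefore, for $f\in U^+$, all coefficients in
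 $$
 \sigma(f)=\sum\nolimits_{p,q\ge0}f_{pq}\,s_1^ps_2^q
 $$
belong to every $L_j^+$, and so to $U^+$. Clearly $f_{00}=f$.

Choose $e_1,e_2\in J$ with $\alpha=\theta(u_k)+e_1\theta(x_k)$ and
$\beta=\theta(v_k)+e_2\theta(x_k)$, and define
 $$
 \hat\theta(f):=\sum\nolimits_{p,q\ge0}\theta(f_{pq})\,e_1^pe_2^q,
 \qquad f\in U^+.
 $$
This is a composition of homomorphisms $U^+\to U^+[s_1,s_2]\to R$. It
satisfies~(i) and~(ii), and it satisfies~(iii) on $U^+$. Since $\hat\theta(c)$ is
a unit, $\hat\theta$ extends to $U=U^+[1/c]$. Congruent units have congruent
inverses, so~(iii) holds on $U$.
\end{proof}

Finally, we need a supply of points. If $a\in R^m$ and $a_1,\ldots,a_\ell$ are
units, then the substitution $x\mapsto a$, $u_j,v_j\mapsto1$ is defined on
$L^+[1/c]$ and gives a point. To allow non-units, we use the coprimality
argument known as the starfish lemma (cf.~\cite{BFZ,FP}).

\begin{lemma} \label{lm:ufd}
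Let $A$ be a factorial domain and $h\in A^m$. Suppose that $h_1,\ldots,h_\ell$
are nonzero and pairwise coprime (units are allowed), and that $h_j$ divides
$M_j^+(h)+M_j^-(h)$ for each $j\in[\ell]$. Then the substitution $x\mapsto h$,
$u_j,v_j\mapsto1$ maps $U$ into $A$.
\end{lemma}
\begin{proof}
The substitution is a homomorphism $\varphi$ from $L^+[1/c]$ to the field of
fractions of $A$. Since $\varphi(y_j)\in A$, we have
$\varphi(L_j)\subseteq A[h_i^{-1}\colon i\in[\ell]-\{j\}]$. A prime of $A$
divides at most one of $h_1,\ldots,h_\ell$. So for a suitable $j$, this prime
does not occur in the reduced denominator of any element of $\varphi(L_j)$. Thus
no prime occurs in the reduced denominator of an element of $\varphi(U)$.
\end{proof}

\section{Stability of runs} \label{sec:main}

We keep the exchange matrix $B$ and the sequence $k_1,\ldots,k_T$ fixed. The
main result of the paper is as follows.

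\begin{theorem} \label{tm:main}
Let $a\in(K^\times)^m$, and let $a^t$ and $g^t$ be the corresponding exact values
and tropical solution. Let $0\le r\le N$. If all divisors of an $N$-run
$(\tilde a^t)$ from $a$ have excess at most $r$, then
 \begin{equation} \label{eq:main}
 \nu(\tilde a^t_i-a^t_i)\ge g^t_i+N-r\qquad\text{for all $t$ and $i$}.
 \end{equation}
\end{theorem}

We first prove an integral form of the theorem, which is also what condensation
requires. Take a seed $\Sigma^0=(B,x,u,v)$ and put
 $$
 \Sigma^t=(B^t,x^t,u^t,v^t):=\mu_{k_t}\Sigma^{t-1}.
 $$
By Lemma~\ref{lm:mut},
 $$
 U(\Sigma^0)\supseteq U(\Sigma^1)\supseteq\cdots\supseteq U(\Sigma^T).
 $$
In particular, all $x^t_i$ belong to $U(\Sigma^0)$. The elements $u^t_j,v^t_j$
are monomials in $u,v$. So setting all $u_j,v_j$ equal to 1 turns $x^t_i$ into
the cluster variable $X^t_i$.

\begin{prop} \label{pr:integral}
Let $\theta$ be a point of $\Sigma^0$ with $\theta(u_j)=\theta(v_j)=1$ for all
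$j$, and let $0\le r\le N$. Let $(\tilde a^t)$ be an $N$-run from
$(\theta(x_1),\ldots,\theta(x_m))$ such that $\nu(d_t)\le r$ for all $t$. Then all
$\tilde a^t_i$ belong to $R$, and
 $$
 \tilde a^t_i\equiv\theta(x^t_i)\pmod{\pi^{N-r}}.
 $$
\end{prop}
\begin{proof}
Put $J:=\pi^{N-r}R$. For $t=0,\ldots,T$, we construct a point $\theta_t$ of
$\Sigma^t$ with the following properties:
\begin{itemize}
\item[(P1)] $\theta_t(x^t_i)=\tilde a^t_i$ for all $i$;
\item[(P2)] $\theta_t(u^t_j),\,\theta_t(v^t_j)\in E_N$ for all $j$;
\item[(P3)] $\theta_t(f)\equiv\theta(f)\pmod J$ for all $f\in U(\Sigma^t)$.
\end{itemize}
The proposition then follows from (P1) and (P3).

Take $\theta_0:=\theta$. Suppose that $\theta_{t-1}$ has been constructed, and let
$k:=k_t$. By~(P1), $\theta_{t-1}(x^{t-1}_k)=d_t$. By~(P2) and the inequality
$\nu(d_t)\le r$, both
 $$
 \alpha_t-\theta_{t-1}(u^{t-1}_k)\qquad\text{and}\qquad
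 \beta_t-\theta_{t-1}(v^{t-1}_k)
 $$
lie in $\pi^NR\subseteq d_tJ$. So Lemma~\ref{lm:shift} applies to
$\Sigma^{t-1},\theta_{t-1},k,\alpha_t,\beta_t$ and gives a point $\hat\theta$ of
$\Sigma^{t-1}$. Let $\theta_t$ be its restriction to $U(\Sigma^t)$.

Property (P3) follows from part~(iii) of that lemma and (P3) for $t-1$. The point
$\hat\theta$ sends all $u^{t-1}_j,v^{t-1}_j$ to the group $E_N$, so (P2) follows
from~\eqref{eq:seedmut}. For $i\ne k$, (P1) follows from part~(ii) of the lemma.
For $i=k$, apply $\hat\theta$ to the identity
 $$
 x^{t-1}_kx^t_k=u^{t-1}_kM_k^+(x^{t-1})+v^{t-1}_kM_k^-(x^{t-1}).
 $$
We obtain
 $$
 d_t\,\theta_t(x^t_k)=\alpha_tM_k^+(\tilde a^{t-1})+\beta_tM_k^-(\tilde a^{t-1})
 =d_t\,\tilde a^t_k,
 $$
and it remains to cancel $d_t\ne0$.
\end{proof}

\noindent\textbf{Remark 2.} An error made at the index $k$ spreads to the
coefficients of other relations, by~\eqref{eq:seedmut}. We leave those
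coefficients as they are until their own relation is used. For this reason only
the actual divisors enter the bound, one at a time.

\begin{proof}[Proof of Theorem~\ref{tm:main}]
The idea is to divide out the tropical solution and to treat $\pi$ as one more
frozen variable. Let $\hat B^t$ be obtained from $B^t$ by appending the row
 $$
 \gamma^t_j:=\sum\nolimits_{i\in[m]}g^t_i\,b^t_{ij},\qquad j\in[\ell].
 $$

We assert that $\hat B^t=\mu_{k_t}\hat B^{t-1}$. To check this, put $k:=k_t$, omit
the superscript $t-1$, and replace the superscript $t$ by a prime. Let
$G^\pm:=\sum_i[\pm b_{ik}]_+\,g_i$ and $G:=\min\{G^+,G^-\}$. Since
$\gamma_k=G^+-G^-$, we have
 \begin{equation} \label{eq:G}
 g_k+g'_k=G\qquad\text{and}\qquad G^\pm-G=[\pm\gamma_k]_+.
 \end{equation}
Clearly $\gamma'_k=-\gamma_k$. For $j\ne k$, formulas~\eqref{eq:mut}
and~\eqref{eq:G} give
 \begin{align*}
 \gamma'_j&=\gamma_j-(g_k+g'_k)\,b_{kj}+G^+[b_{kj}]_+-G^-[-b_{kj}]_+\\
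          &=\gamma_j+[\gamma_k]_+[b_{kj}]_+-[-\gamma_k]_+[-b_{kj}]_+ .
 \end{align*}
This is the mutation rule for the new row, as asserted.

Now put $\hat a^t_i:=\pi^{-g^t_i}\,\tilde a^t_i$ for $i\in[m]$, and
$\hat a^t_{m+1}:=\pi$. Dividing~\eqref{eq:run} by $\pi^G$ and using~\eqref{eq:G},
we get
 $$
 \hat a_k\,\hat a'_k=\alpha_t\,\pi^{[\gamma_k]_+}M_k^+(\hat a)
                    +\beta_t\,\pi^{[-\gamma_k]_+}M_k^-(\hat a),
 $$
where $M_k^\pm$ are still the monomials of $B^{t-1}$. So $(\hat a^t)$ is an
$N$-run for $\hat B^0$. The valuations of its divisors are the excesses of the
original divisors. The same calculation, with an indeterminate in place of $\pi$
and without errors, shows that the cluster variables for $\hat B^0$ are
 $$
 x_{m+1}^{-g^t_i}\,
 X^t_i\bigl(x_{m+1}^{g^0_1}x_1,\ldots,x_{m+1}^{g^0_m}x_m\bigr),\qquad i\in[m].
 $$
Their values at $\hat a^0$ are $\pi^{-g^t_i}a^t_i$.

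The first $m$ coordinates of $\hat a^0$ are units, and the last one is frozen and
lies in $R$. So evaluation at $\hat a^0$, with all coefficients equal to 1, is a
point. Proposition~\ref{pr:integral} yields
$\pi^{-g^t_i}(\tilde a^t_i-a^t_i)\in\pi^{N-r}R$, which is~\eqref{eq:main}.
\end{proof}

The hypothesis of Theorem~\ref{tm:main} concerns the computed divisors, so it can
be checked during the computation. One can also state it in terms of the exact
values.

\begin{corollary} \label{cor:apriori}
Let $a\in(K^\times)^m$ and $N>2r\ge0$. Suppose that
$\nu(a^{t-1}_{k_t})\le g^{t-1}_{k_t}+r$ for all $t$. Then for any choice of
$\alpha_t,\beta_t\in E_N$, no divisor in~\eqref{eq:run} vanishes,
and~\eqref{eq:main} holds.
\end{corollary}
\begin{proof}
Assume by induction that the first $t-1$ divisors have excess at most $r$, and
let $k:=k_t$. Applying the theorem to the first $t-1$ steps, we obtain
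 $$
 \nu(d_t-a^{t-1}_k)\ge g^{t-1}_k+N-r>g^{t-1}_k+r\ge\nu(a^{t-1}_k).
 $$
Hence $\nu(d_t)=\nu(a^{t-1}_k)$. So $d_t$ is nonzero and has excess at most $r$.
\end{proof}

\section{Examples} \label{sec:examples}

\noindent\textbf{1.} The bound~\eqref{eq:main} is attained. Take $m=\ell=2$,
$b_{12}=-b_{21}=1$, and the sequence of indices $1,2,1$. The successive values
obey $z_{t+1}z_{t-1}=z_t+1$. Let $1\le r\le N$, and start from the units $z_1=1$
and $z_2=\pi^r-1$, so that $g=0$. The three divisors are $z_1$, $z_2$ and
$z_3=\pi^r$. Perform the first two steps exactly, and in the third step replace
the summand $1$ by $1+\pi^N$. The resulting error in $z_5$ is exactly $\pi^{N-r}$.
\medskip

\noindent\textbf{2.} The Somos-4 recurrence
$z_{t+4}z_t=z_{t+3}z_{t+1}+z_{t+2}^2$ comes from the matrix
 $$
 B=\begin{pmatrix}0&-1&2&-1\\ 1&0&-3&2\\ -2&3&0&-1\\ 1&-2&1&0\end{pmatrix}
 $$
and the sequence $1,2,3,4,1,2,\ldots$. Indeed, $\mu_1B$ becomes $B$ when its
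indices are listed in the order $2,3,4,1$. Starting from four ones, we get
 $$
 1,\,1,\,1,\,1,\,2,\,3,\,7,\,23,\,59,\,314,\,1529,\,8209,\,83313,\,620297,\,\ldots
 $$
The last four displayed terms are congruent to 1 modulo 4. By the Laurent
property, the sequence has period 10 modulo 4. So every fifth term is even, and
no term is divisible by 4.

Take $K=\Qset_2$. A step-by-step estimate charges one binary digit for each even
divisor, and soon guarantees nothing. By Corollary~\ref{cor:apriori}, for $N\ge3$
every term of every $N$-run is correct modulo $2^{N-1}$, however long the run is.
\medskip

\noindent\textbf{3.} The Somos-5 recurrence and the two-term Gale--Robinson
recurrences also arise from sequences of mutations~\cite{FM}. So
Theorem~\ref{tm:main} applies to them, with any nonzero initial values.

\section{Proof of Robbins' conjecture} \label{sec:robbins}

The entries of a matrix over $R$ need not be units, and Robbins' bound refers to
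valuations rather than excesses. We therefore use Proposition~\ref{pr:integral}
together with Lemma~\ref{lm:ufd}.

\begin{theorem} \label{tm:robbins}
Let $\tilde D$ be an $N$-condensation of an $n\times n$ matrix over $R$, $n\ge2$.
Suppose that all its divisors have valuation at most $r$, where $r\le N$. Then all
$\tilde D_k(i,j)$ belong to $R$, and
 $$
 \tilde D_k(i,j)\equiv D_k(i,j)\pmod{\pi^{N-r}}.
 $$
In particular, $\tilde D_n(1,1)$ is congruent to the determinant modulo
$\pi^{N-r}$.
\end{theorem}

It is well known that~\eqref{eq:dodg}, in the form of the octahedron recurrence,
is a sequence of mutations; see, e.g.,~\cite{Sp}. We verify the finite version
that we need.

For $p=(\xi,\eta)\in\Zset^2$, put $|p|:=|\xi|+|\eta|$. Two points $p,q$ are
\emph{neighbors} if $|p-q|=1$. For $k\in[n]$, let
 $$
 V_k:=\{p\in\Zset^2\,\colon\ |p|\le n-k,\ \ |p|\equiv n-k\pmod 2\}.
 $$
Our index set is $V_1\cup V_2=\{p\,\colon|p|\le n-1\}$, and the points with
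$|p|\le n-2$ are mutable. Define an exchange matrix by
 \begin{equation} \label{eq:octa}
 b_{qp}:=\begin{cases}
 (-1)^{|p|} & \text{if $q-p=\pm(1,0)$,}\\
 -(-1)^{|p|} & \text{if $q-p=\pm(0,1)$,}\\
 0 & \text{otherwise.}
 \end{cases}
 \end{equation}
Its mutable block is skew-symmetric. We mutate in $n-1$ \emph{rounds}. Round $k$
mutates once at each point of $V_{k+1}$, in any order.

\begin{lemma} \label{lm:rounds}
At the start of round $k$, each column $p$ with $|p|\le n-k-1$ is $(-1)^{k-1}$
times the column given by~\eqref{eq:octa}. For $p\in V_{k+1}$, it remains so until
the mutation at $p$ in this round.
\end{lemma}
\begin{proof}
The first assertion is trivial for $k=1$; assume it for $k$. A mutation at $q$
changes a column $p\ne q$ only if $b_{qp}\ne0$. No two points of $V_{k+1}$ are
neighbors. So during round $k$, a column $p\in V_{k+1}$ is changed only by its own
mutation, which negates it. This gives the second assertion, and the induction
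step for these columns.

Now let $|p|\le n-k-2$ and $p\notin V_{k+1}$. The four neighbors of $p$ belong to
$V_{k+1}$. The mutation at such a neighbor $q$ negates $b_{qp}$.
By~\eqref{eq:mut}, it also adds the old value of $b_{qp}$ to $b_{sp}$ for each $s$
with $b_{sq}=b_{qp}$, and changes nothing else in column $p$. These points $s$ are
neighbors of $q$, so they lie outside $V_{k+1}$. Hence the four mutations act on
column $p$ independently, and the other mutations of the round do not affect it.

Since $|p|$ and $|q|$ have different parity, $b_{sq}=b_{qp}$ means that $s-q$ is
perpendicular to $q-p$. Thus $s=p+(\pm1,\pm1)$. Each such $s$ arises from one
horizontal and one vertical neighbor of $p$, and the two contributions have
opposite signs. So the round simply negates column $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:robbins}]
Place $\tilde D_k(i,j)$ at the point
 $$
 (\xi,\eta)=(i+j+k-n-2,\;i-j).
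 $$
Since $|\xi|+|\eta|=\max\{|\xi+\eta|,|\xi-\eta|\}$, for $k\ge1$ this is a bijection
from $[n-k+1]^2$ onto $V_k$. The values of level $0$ that occur
in~\eqref{eq:ncond} occupy $V_2$. In~\eqref{eq:ncond}, the new value and the
divisor occupy the same point $p\in V_{k+1}$. The first product is taken over the
two horizontal neighbors of $p$, and the second over its two vertical neighbors.

Multiply every value placed at $(\xi,\eta)$ by the sign
$\epsilon(\eta):=(-1)^{\eta(\eta-1)/2}$. We have
 \begin{equation} \label{eq:signs}
 \epsilon(\eta)^2=1\qquad\text{and}\qquad\epsilon(\eta-1)\,\epsilon(\eta+1)=-1,
 \end{equation}
so the minus sign in~\eqref{eq:ncond} becomes a plus. By Lemma~\ref{lm:rounds}, the
two monomials used by each of our mutations are exactly the horizontal and the
vertical product, in some order. Thus the signed condensation is an $N$-run for
the matrix~\eqref{eq:octa}. In it, round $k$ replaces level $k-1$ by level $k+1$
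on $V_{k+1}$.

It remains to find a point for this run. Let $A$ be the polynomial ring over
$\Zset$ in the entries of a generic $n\times n$ matrix. For $p=(\xi,\eta)\in V_1$,
let $h_p\in A$ be the corresponding entry multiplied by $\epsilon(\eta)$. For
$p\in V_2$, let $h_p:=\epsilon(\eta)$. These elements are nonzero and pairwise
coprime. If $p\in V_2$, then $h_p$ is a unit. If $p\in V_1$ is mutable, then its
four neighbors lie in $V_2$, and~\eqref{eq:signs} gives
 $$
 M_p^+(h)+M_p^-(h)=0.
 $$
In both cases $h_p$ divides $M_p^+(h)+M_p^-(h)$. So Lemma~\ref{lm:ufd} provides a
homomorphism $\varphi:U(\Sigma^0)\to A$.

The elements $\varphi(x^t_p)$ satisfy the exact recurrence. By~\eqref{eq:dodg}, so
do the signed minors of the generic matrix, and these are nonzero. By induction on
$t$, the two families coincide. Composing $\varphi$ with evaluation at the given
matrix, we obtain a point $\theta$ which sends all coefficients to 1 and the
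$x^t_p$ to the signed minors $\pm D_k(i,j)$. Now apply
Proposition~\ref{pr:integral}. (Here $r\ge0$, since the first divisors equal 1.)
\end{proof}

\noindent\textbf{Remark 5.} The exponent $N-r$ cannot be increased. The matrix
 $$
 \begin{pmatrix}0&1&0\\ 1&\pi^r&1\\ 0&1&0\end{pmatrix}
 $$
has determinant 0, and its divisors are $1$ and $\pi^r$. Compute level 2 exactly,
and take $\alpha=1+\pi^N$, $\beta=1$ in the last step. The result is $\pi^{N-r}$.

\section{Applications to Pl\"ucker relations and planar flows} \label{sec:flows}

Let $2\le k\le n-2$. Two $k$-element subsets $I,J$ of $[n]$ are \emph{weakly
separated} if there are no cyclically ordered $a,b,c,d$ with $a,c\in I-J$ and
$b,d\in J-I$. By a \emph{maximal collection} we mean an inclusion-wise maximal
collection of pairwise weakly separated $k$-sets. Writing $Xab$ for
$X\cup\{a,b\}$, the maximal minors of a $k\times n$ matrix satisfy
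 \begin{equation} \label{eq:P4}
 f(Xac)\,f(Xbd)=f(Xab)\,f(Xcd)+f(Xad)\,f(Xbc)
 \end{equation}
for cyclically ordered $a,b,c,d\notin X$. If a maximal collection contains $Xac$
and the four sets on the right, then replacing $Xac$ by $Xbd$ is called a
\emph{flip}.

We use the following results of Scott~\cite{Sc} and of Oh, Postnikov and
Speyer~\cite{OPS}. The algebra over $\Cset$ generated by the maximal minors of a
generic $k\times n$ matrix is a cluster algebra. The minors indexed by a maximal
collection form one of its extended clusters. A flip gives another maximal
collection, and is a mutation with the exchange relation~\eqref{eq:P4}. Any two
maximal collections are connected by flips. In particular, we may speak of an
$N$-run along a sequence of flips.

\begin{corollary} \label{cor:pluck}
Take the minors of a $k\times n$ matrix over $R$ indexed by a maximal collection.
Consider an $N$-run from these values along any sequence of flips. If its divisors
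have valuation at most $r$, where $0\le r\le N$, then each computed value is
congruent to the corresponding minor modulo $\pi^{N-r}$.
\end{corollary}
\begin{proof}
Let $A$ be the polynomial ring over $\Zset$ in the entries of a generic matrix, and
let $h$ list its minors from the collection. They are pairwise non-associate
irreducible polynomials. Each quotient $(M_j^+(h)+M_j^-(h))/h_j$ is a cluster
variable, hence a polynomial over $\Cset$. By Gauss' lemma it lies in $A$. So
Lemma~\ref{lm:ufd}, followed by evaluation at the given matrix, yields a point. Its
values along the flips are the minors, by~\eqref{eq:P4} for the generic matrix.
Apply Proposition~\ref{pr:integral}.
\end{proof}

For functions generated by flows, the tropical solution has a direct meaning.
Following~\cite{DKK}, let $n,n'\ge2$, and consider the grid with the vertex set
$[n]\times[n']$ and the edges $(i,j)\to(i-1,j)$ and $(i,j)\to(i,j+1)$. Let
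$\Escr$ be the set of pairs $(I|I')$ with $I\subseteq[n]$, $I'\subseteq[n']$ and
$|I|=|I'|$. An \emph{$(I|I')$-flow} is a system of $|I|$ vertex-disjoint directed
paths from the vertices $(i,1)$, $i\in I$, to the vertices $(1,j)$, $j\in I'$.
For a weighting $w$ of the vertices by elements of $K^\times$, put
 $$
 f_w(I|I'):=\sum_\phi\,\prod_{z\in\phi}w(z),\qquad
 g_w(I|I'):=\min_\phi\,\sum_{z\in\phi}\nu(w(z)),
 $$
where $\phi$ runs over the $(I|I')$-flows and $z$ over the vertices of $\phi$.

Let $\Dscr\subset\Escr$ consist of the empty pair and the pairs of intervals at
least one of which contains 1. By~\cite[Sec.~7]{DKK}, each pair in $\Dscr$ has
exactly one flow, and arbitrary nonzero values on the nonempty pairs of $\Dscr$ are
attained by $f_w$ for exactly one $w$.

Identify $(I|I')$ with the $n'$-element set
$I\cup\{n+n'+1-j\,\colon j\in[n']-I'\}$. By Lindstr\"om's lemma~\cite{Li}, $f_w$
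is the function of minors of an $n'\times n$ matrix. Appending an antidiagonal
block of alternating signs turns these minors into the maximal minors of an
$n'\times(n+n')$ matrix. So $f_w$ satisfies~\eqref{eq:P4}. Under this
identification, $\Dscr$ is a cyclic shift of the standard maximal collection
indexed by rectangular Young diagrams.

It is shown in~\cite[Theorem~7.1]{DKK} that the exact solutions of the three-term
relations over a semiring with division are generated by flows. Here is the
counterpart for approximate solutions.

\begin{corollary} \label{cor:flows}
Let $\tilde f:\Escr\to K^\times$ and $\tilde f(\emptyset|\emptyset)=1$. Suppose
that $\tilde f$ satisfies every relation~\eqref{eq:P4} after the two terms on the
right are multiplied by suitable elements of $E_N$. Let $w$ be the weighting with
$f_w=\tilde f$ on $\Dscr$, and let $r$ be the maximum of $\nu(\tilde f)-g_w$ on
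$\Escr$. If $r\le N$, then
 $$
 \nu\bigl(\tilde f(I|I')-f_w(I|I')\bigr)\ge g_w(I|I')+N-r
 \qquad\text{for all $(I|I')\in\Escr$}.
 $$
\end{corollary}
\begin{proof}
A given pair belongs to some maximal collection, so it is reached from $\Dscr$ by a
sequence of flips. The values of $\tilde f$ along this sequence form an $N$-run.

For indeterminate weights, each cluster variable of the sequence, evaluated at the
monomials $f_w|_\Dscr$, equals the corresponding value of $f_w$. This is an identity
of Laurent polynomials in the weights. Hence the exact values of the run are those
of $f_w$.

For indeterminate weights, \eqref{eq:P4} is also an identity between polynomials
with nonnegative coefficients. So it holds over $(\Zset,\min,+)$, that is, for
$g_w$. On $\Dscr$ we have $g_w=\nu(f_w)$, since the flows are unique. Thus $g_w$ is
the tropical solution of the run, and $r\ge0$. All divisors have excess at most
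$r$, and Theorem~\ref{tm:main} gives the result.
\end{proof}

\end{document}
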